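\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\idl}[1]{\mathfrak{#1}}

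\title{A Cohen structure theorem for chain rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  A chain ring is a commutative ring whose ideals are totally ordered.
  Kaplansky asked whether every chain ring is a quotient of a valuation domain.
  This holds in the noetherian case by Cohen's theory,
  while Fuchs--Salce and Fuchs--Shelah found counterexamples
  of a set-theoretic nature.

  We prove that the answer is positive for every chain ring
  without an uncountable descending sequence of principal ideals.
  This includes all countable chain rings
  and all chain rings of finite Krull dimension.
  We also prove it for all maximal chain rings,
  and we show that in characteristic~\(p\),
  a complete \(F\)-finite valued field of rank one
  is determined by any nontrivial truncation of its valuation ring.
  As an application,
  every mixed characteristic valuation domain of finite rank
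  agrees modulo~\(p\) with a truncation of one of characteristic~\(p\).
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

All rings are commutative.
A \emph{chain ring} is a nonzero ring
whose ideals are totally ordered by inclusion.

We study when a chain ring comes from a valuation domain.
Section~\ref{ss:id} describes the problem and our method,
Section~\ref{ss:res} contains the statements,
and Section~\ref{ss:app} draws two consequences.

\subsection{Ideas}\label{ss:id}

The obvious examples of chain rings
are the quotients of valuation domains.
Kaplansky's problem (see~\cite{FuchsShelah})
asks whether there are others.
Among noetherian rings there are none:
It follows from Cohen's structure theory~\cite{Cohen}
that an artinian chain ring
is a quotient of a discrete valuation ring;
see Hungerford~\cite{Hungerford} and McLean~\cite{McLean}.
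Shores~\cite{Shores} answered the analogous question
for monoids of principal ideals,
and Ohm--Vicknair~\cite{OhmVicknair} treated monoid rings.

In full generality the answer is negative.
Fuchs--Salce~\cite{FuchsSalce} gave a counterexample
under an additional set-theoretic hypothesis,
which Fuchs--Shelah~\cite{FuchsShelah} removed;
see also Osofsky~\cite{Osofsky}.
These examples are square-zero extensions of a valuation domain
by a nonstandard uniserial module,
and they depend on uncountable chains of ideals.
They say nothing about chain rings
that are countable, finite-dimensional, or maximal.
To our knowledge,
the problem has remained open in each of these cases,
even in Krull dimension zero.

Our approach has two parts.
The first one lets the chain ring~\(R\) grow.
We build a valuation domain mapping to an ultrapower of~\(R\)
by adjoining one variable at a time,
so that the only geometry needed is that of the affine line.
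The difficulty is that division in~\(R\) is not unique,
and the images of all the fractions have to be chosen consistently.
We make these choices by induction on the degree.
The polynomials that require a real choice
are a version of the key polynomials
of MacLane~\cite{MacLane} and Vaqui\'e~\cite{Vaquie}.

The second part returns from the ultrapower to~\(R\).
Being a quotient of a valuation domain does not descend,
but flatness properties of the cotangent complex do.
Thus the calculations of Gabber--Ramero~\cite{GR} for valuation domains
carry over to arbitrary chain rings.
Deformation theory then lets us thicken~\(R\) until it becomes a domain.
Set theory intervenes only in
the passage from flat dimension to projective dimension.
No form of resolution of singularities is used.

\subsection{Results}\label{ss:res}

\begin{definition}\label{d:short}
  We call a chain ring \emph{short}
  if it has no strictly decreasing sequence of principal ideals
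  indexed by~\(\omega_{1}\).
\end{definition}

Countable chain rings are short.
So are chain rings of any cardinality
with countably many prime ideals (Lemma~\ref{l:primes}),
e.g., those of finite Krull dimension.

\begin{Theorem}\label{main_short}
  Every short chain ring~\(R\) is a quotient of a valuation domain.
  If \(R\) is an \(\FF_{p}\)-algebra,
  the valuation domain can be taken to have characteristic~\(p\).
\end{Theorem}

\begin{remark}
  By~\cite{FuchsShelah},
  shortness cannot be omitted.
  Theorem~\ref{main_short} says that
  the uncountable chains occurring there
  must occur in any counterexample.
\end{remark}

Recall that a chain ring is \emph{maximal}
if it is linearly compact in the discrete topology,
i.e., if every chain of cosets of ideals has nonempty intersection.
For these rings no countability is needed:

\begin{Theorem}\label{main_max}
  Every maximal chain ring~\(R\) is a quotient of a maximal valuation domain.
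  If \(R\) is an \(\FF_{p}\)-algebra,
  the valuation domain can be taken to have characteristic~\(p\).
\end{Theorem}

Both theorems rest on the following complete intersection property.
For a chain ring~\(R\),
we put \(k=\FF_{p}\) if \(pR=0\) for a prime~\(p\)
and \(k=\ZZ\) otherwise,
and we call \(k\) the \emph{base} of~\(R\).

\begin{Theorem}\label{main_cot}
  Let \(R\) be a chain ring with base~\(k\)
  and \(a\in R\) a nonzero nonunit.
  Then the cotangent complex \(L_{(R/a)/k}\) has flat dimension~\(\leq1\).
  If \(R\) is short, it has projective dimension~\(\leq1\).
\end{Theorem}

Cohen's theory also has a uniqueness part.
It extends as follows:

\begin{Theorem}\label{main_uni}
  Let \(V\) and~\(V'\) be complete valuation domains
  of rank one and characteristic~\(p\).
  Assume that \(K=\Frac V\) is finite over~\(K^{p}\).
  If \(V\) and~\(V'\) have a common nonzero quotient
  that is not a field,
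  then they are isomorphic.
\end{Theorem}

\subsection{Applications}\label{ss:app}

First, no first-order sentence detects
the failure of Kaplansky's problem:

\begin{corollary}\label{c:elem}
  Every chain ring is elementarily equivalent
  to a quotient of a valuation domain.
\end{corollary}

\begin{proof}
  Apply Theorem~\ref{main_short}
  to a countable elementary subring.
\end{proof}

Second, we can change the characteristic.
For discrete valuation rings,
the following is the starting point
of the theory of close local fields
of Krasner and Deligne~\cite{Deligne}.
For perfectoid fields,
it is provided by tilting~\cite{Scholze}.

\begin{corollary}\label{c:tilt}
  Let \(V\) be a valuation domain of mixed characteristic \((0,p)\)
  that is short (e.g., of finite rank) or maximal.
  Then \(V/p\simeq V'/t\)
  for a valuation domain~\(V'\) of characteristic~\(p\)
  and a nonzero element \(t\in V'\).
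\end{corollary}

\begin{proof}
  If \(V/p\) is a field, we take \(V'=(V/p)[[t]]\).
  Otherwise \(p=xy\) for nonunits \(x\) and~\(y\).
  They are nonzero in~\(V/p\), where \(\Ann(x)=(y)\).
  By Theorem~\ref{main_short} or~\ref{main_max},
  we have \(V/p\simeq V'/J\) with \(V'\) of characteristic~\(p\).
  Lifts \(x'\), \(y'\in V'\) of \(x\),~\(y\)
  satisfy \(J\subset(x')\) and \((J:x')=(y')\).
  Hence \(J=(x'y')\).
\end{proof}

\subsection*{Outline}

Section~\ref{s:ca} collects elementary facts,
including the bound on projective dimension that uses shortness.
Section~\ref{s:emb} embeds a countable chain ring
into a quotient of a valuation domain.
From this, we deduce Theorem~\ref{main_cot} in Section~\ref{s:cot}.
Theorems~\ref{main_short}, \ref{main_max}, and~\ref{main_uni}
are proven in Section~\ref{s:def}.

\section{Some commutative algebra}\label{s:ca}

We discuss shortness in Section~\ref{ss:short}
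and its effect on flat modules in Section~\ref{ss:flat}.
Section~\ref{ss:glue} gives a way to bound projective dimension
using a localization.

Complexes are indexed homologically,
and tensor products involving them are derived.
A connective complex~\(C\)
has \emph{flat dimension} \(\leq1\)
if \(H_{i}(C\otimes M)=0\) for all modules~\(M\) and all \(i\geq2\).
It has \emph{projective dimension} \(\leq1\)
if \(\Ext^{i}(C,M)=0\) for all modules~\(M\) and all \(i\geq2\).

\subsection{Short chain rings}\label{ss:short}

A chain ring is local,
its finitely generated ideals are principal,
and the radical of a proper ideal is prime.
We often use that
\begin{equation}\label{e:ann}
  xy\neq0\quad\text{implies}\quad\Ann(x)\subset(y),
\end{equation}
which holds because the opposite inclusion fails.

Quotients of short chain rings are short.
In a short chain ring,
any nonempty subset~\(H\) contains a sequence
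\(r_{0}\mid r_{1}\mid\dotsb\)
such that each element of~\(H\) divides some~\(r_{n}\);
otherwise transfinite recursion would produce
a sequence forbidden by Definition~\ref{d:short}.

\begin{lemma}\label{l:primes}
  A chain ring with countably many prime ideals is short.
\end{lemma}

\begin{proof}
  Suppose that the ideals \((r_{\alpha})\) for \(\alpha<\omega_{1}\)
  strictly decrease.
  In particular, they are nonzero.
  For \(\alpha<\beta\),
  put \(\idl{a}_{\alpha\beta}=(r_{\beta}:r_{\alpha})\).
  By~\eqref{e:ann},
  this proper ideal is generated by any~\(q\)
  with \(r_{\beta}=qr_{\alpha}\).
  Hence \(\idl{a}_{\alpha\gamma}=\idl{a}_{\alpha\beta}\idl{a}_{\beta\gamma}\).
  The primes \(\sqrt{\idl{a}_{\alpha\beta}}\)
  are monotone in each index,
  and a monotone \(\omega_{1}\)-sequence of primes is eventually constant.
  Using this first for~\(\beta\) and then for~\(\alpha\),
  we pass to a subsequence of length~\(\omega_{1}\)
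  for which all these primes agree.

  Write \(\idl{a}_{01}=(q)\).
  For some~\(n\),
  there are \(\beta_{1}<\beta_{2}<\dotsb\)
  with \(\idl{a}_{\beta_{i},\beta_{i}+1}^{n}\subset(q)\).
  Any product of \(n\) of the ideals \(\idl{a}_{\beta_{i},\beta_{i}+1}\)
  then lies in~\((q)\).
  So for \(\gamma\) above all~\(\beta_{i}\),
  we have \(\idl{a}_{0\gamma}\subset(q^{m})\) for every~\(m\).
  Since \(\idl{a}_{0\gamma}\) also contains a power of~\(q\),
  we get \(\idl{a}_{0\gamma}=q\idl{a}_{0\gamma}\).
  Thus \(\idl{a}_{0\gamma}=0\), which contradicts \(r_{\gamma}\neq0\).
\end{proof}

\subsection{Flat modules}\label{ss:flat}

Over a valuation domain,
a flat module is filtered by flat modules of rank one.
We adapt this familiar argument to the presence of zero divisors:

\begin{proposition}\label{p:flat}
  A flat module over a short chain ring~\(R\)
  has projective dimension~\(\leq1\).
\end{proposition}

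\begin{proof}
  We show that every nonzero flat module~\(F\)
  has a nonzero submodule~\(U\) of projective dimension~\(\leq1\)
  with \(F/U\) flat.
  By transfinite iteration,
  \(F\) then has a continuous filtration
  whose graded pieces have projective dimension~\(\leq1\),
  and Auslander's lemma~\cite[Proposition~3]{Auslander} applies.

  Fix a nonzero \(x\in F\)
  and put \(H=\{r\in R\mid x\in rF\}\).
  Note that \(0\notin H\).
  Choose \(1=r_{0}\mid r_{1}\mid\dotsb\) in~\(H\)
  such that each element of~\(H\) divides some~\(r_{n}\),
  and write \(r_{n+1}=r_{n}b_{n}\).
  We construct \(x_{n}\in F\)
  with \(x_{0}=x\) and \(x_{n}=b_{n}x_{n+1}\).
  Given~\(x_{n}\), we have \(r_{n}x_{n}=x=r_{n}b_{n}z\) for some~\(z\).
  By flatness and~\eqref{e:ann},
  \(x_{n}-b_{n}z\in\Ann(r_{n})F\subset b_{n}F\),
  so \(x_{n+1}\) exists.

  Let \(U\) be the colimit of
  \(R\xrightarrow{b_{0}}R\xrightarrow{b_{1}}\dotsb\),
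  with generators \(e_{0}\), \(e_{1}\),~\dots.
  It has projective dimension~\(\leq1\),
  and \(e_{n}\mapsto x_{n}\) defines a nonzero map \(U\to F\).
  We claim that \(U/cU\to F/cF\) is injective for each \(c\in R\).
  Suppose that \(rx_{n}\in cF\).
  By flatness, \(x_{n}\in dF\) for some~\(d\) with \(rd\in(c)\).
  Then \(r_{n}d\) lies in~\(H\),
  so it divides \(r_{m}=r_{n}b\) for some \(m\geq n\),
  where \(b=b_{n}\dotsm b_{m-1}\).
  By~\eqref{e:ann}, \(d\) divides~\(b\).
  Hence \(re_{n}=rbe_{m}\in cU\), as claimed.

  The case \(c=0\) shows that \(U\) is a submodule of~\(F\).
  The general case shows that \(\Tor_{1}(F/U,R/c)=0\) for all~\(c\),
  so \(F/U\) is flat.
\end{proof}

\subsection{Gluing}\label{ss:glue}

\begin{lemma}\label{l:glue}
  Let \(C\) be a connective complex over a ring~\(A\),
  and let \(b_{0}\), \(b_{1}\),~\dots\ be elements of~\(A\).
  Assume the following:
  \begin{enumerate}
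    \item
      We have \(\Ext^{i}(C,M)=0\) for \(i\geq2\)
      whenever \(M\) is killed by some~\(b_{n}\).
    \item
      The localization \(C'=C[b_{0}^{-1},b_{1}^{-1},\dotsc]\)
      has projective dimension~\(\leq1\) over~\(A\).
  \end{enumerate}
  Then \(C\) has projective dimension~\(\leq1\).
\end{lemma}

\begin{proof}
  We may assume that each~\(b_{n}\) is repeated infinitely often,
  so that \(C'\) is the colimit of
  \(C\xrightarrow{b_{0}}C\xrightarrow{b_{1}}\dotsb\).
  Let \(M\) be a module and \(E=\Ext^{i}(C,M)\) with \(i\geq2\).
  The cone of~\(b_{n}\) on~\(M\)
  has homology in degrees \(0\) and~\(1\), killed by~\(b_{n}\).
  So \(b_{n}\) is surjective on~\(E\) by~(1).
  Hence the limit of
  \(E\xleftarrow{b_{0}}E\xleftarrow{b_{1}}\dotsb\)
  surjects onto~\(E\).
  By the Milnor sequence,
  this limit is a quotient of \(\Ext^{i}(C',M)\),
  which vanishes by~(2).
\end{proof}

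\section{Chain rings and valuation domains}\label{s:emb}

The goal of this section is the following:

\begin{theorem}\label{t:emb}
  Let \(R\) be a countable chain ring with base~\(k\)
  and \(R^{*}\) its ultrapower for a nonprincipal ultrafilter on~\(\NN\).
  Then there are a valuation domain \(V\supset k\)
  and a ring map \(V\to R^{*}\) whose image contains~\(R\).
\end{theorem}

Section~\ref{ss:frame} solves the multiplicative version of the problem.
Section~\ref{ss:var} takes addition into account for one variable,
and Section~\ref{ss:emb} concludes.

\subsection{Frames}\label{ss:frame}

\begin{definition}
  A \emph{frame} for a chain ring~\(R\) consists of
  an abelian group~\(G\),
  a submonoid \(P\subset G\) with \(G=P\cup P^{-1}\),
  and a surjective map of monoids \(\theta\colon P\to(R,\cdot)\)
  with \(\theta^{-1}(R^{\times})=P^{\times}\).
\end{definition}

The proof below is the usual algorithm
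for principalizing monomial ideals
by blowups in codimension two; cf.~\cite{Goward}.

\begin{lemma}\label{l:frame}
  Every countable chain ring~\(R\) has a frame
  such that \(\theta\colon P^{\times}\to R^{\times}\)
  has a multiplicative section.
\end{lemma}

\begin{proof}
  Let \(G_{0}\) be the free abelian group on the set~\(R\),
  written additively.
  We consider bases of~\(G_{0}\)
  equipped with a monoid map~\(\theta\) to~\((R,\cdot)\)
  from the monoid that they generate.
  We start with the tautological one.
  Given distinct basis elements \(e\) and~\(e'\),
  one of \(\theta(e)\) and \(\theta(e')\) divides the other.
  If, say, \(\theta(e')=\theta(e)q\),
  we can replace~\(e'\) with \(e'-e\) and put \(\theta(e'-e)=q\).
  This \emph{move} enlarges the monoid and extends~\(\theta\).

  Suppose that \(g\in G_{0}\) has coefficients of both signs.
  Let \(m>0\) and \(m'<0\) be the largest and the smallest one,
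  and make a move at two basis elements having these coefficients.
  In either direction,
  one of the two coefficients is replaced with \(m+m'\),
  which lies strictly between \(m'\) and~\(m\),
  and the others do not change.
  So either \(m-m'\) drops,
  or it stays the same and the number of extremal coefficients drops.
  After finitely many moves, \(g\) or~\(-g\) lies in the monoid.

  We do this for each of the countably many~\(g\) in turn,
  take the union of the monoids,
  and invert the elements that map to units.
  This gives a frame \((G_{0},P_{0},\theta)\).
  Then \(G=G_{0}\times R^{\times}\) and \(P=P_{0}\times R^{\times}\)
  with \((g,u)\mapsto\theta(g)u\) is as desired.
\end{proof}

\subsection{Adjoining a variable}\label{ss:var}

In this subsection,
\((R,G,P,\theta)\) is an ultrapower of a framed chain ring
for a nonprincipal ultrafilter on~\(\NN\).
It is again a framed chain ring,
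and it is \(\aleph_{1}\)-saturated.

\begin{definition}
  A \emph{lift} is a countable field~\(K\)
  with a homomorphism \(\lambda\colon K^{\times}\to G\)
  such that \(V=\lambda^{-1}(P)\cup\{0\}\) is a subring of~\(K\)
  and \(\theta\lambda\), extended by \(0\mapsto0\),
  is a ring map \(V\to R\).
\end{definition}

Here \(V\) is automatically a valuation ring of~\(K\).

\begin{proposition}\label{p:var}
  Let \((K,\lambda)\) be a lift and \(x\in R\).
  Then \(\lambda\) extends to a lift \((K(X),\lambda)\)
  with \(\lambda(X)\in P\) and \(\theta\lambda(X)=x\).
\end{proposition}

As in Milnor's computation of the K-theory of~\(K(X)\) in~\cite{Milnor},
we filter by degree.
For \(n\geq1\),
let \(S_{n}\subset K(X)^{\times}\) be the subgroup
generated by the nonzero polynomials of degree~\(<n\).
We inductively construct
\begin{itemize}
  \item
    an extension of~\(\lambda\) to~\(S_{n}\),
    for which we put \(S_{n}^{+}=\lambda^{-1}(P)\), and
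  \item
    a ring map \(\psi\colon A_{n}\to R\)
    with \(\psi(X)=x\) and \(\psi=\theta\lambda\) on~\(S_{n}^{+}\),
    where \(A_{n}\subset K(X)\) is the subring
    generated by \(X\) and~\(S_{n}^{+}\).
\end{itemize}
For \(n=1\) we have \(S_{1}=K^{\times}\) and \(A_{1}=V[X]\),
and there is nothing to do.
We fix these data for some~\(n\)
and write \(S=S_{n}\) and \(S^{+}=S_{n}^{+}\).

An \emph{enlargement} is a ring \(A_{n}\subset B\subset K(X)\)
with an extension \(\psi\colon B\to R\)
such that \(\psi^{-1}(R^{\times})=B^{\times}\).
It is local; we write \(\idl{m}_{B}\) for its maximal ideal.
Any intermediate ring with an extension of~\(\psi\)
has a \emph{localization} that is an enlargement,
obtained by inverting \(\psi^{-1}(R^{\times})\).
In an enlargement,
\begin{equation}\label{e:dich}
  \text{each \(s\in S\) satisfies either
  \(s\in S^{+}\subset B\) or \(s^{-1}\in\idl{m}_{B}\).}
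\end{equation}
In particular, \(S\cap B=S^{+}\).

We call an enlargement~\(B\) \emph{admissible}
if it is the localization of the subring
generated by~\(S^{+}\) and by those elements of~\(B\)
of the form~\(sf\),
with \(s\in S\) and \(f\) monic of degree~\(n\).
The localization of~\(A_{n}\) is admissible,
since \(X\) is monic of degree~\(n\) or lies in~\(S^{+}\).
The union of a chain of admissible enlargements is admissible.

\begin{lemma}\label{l:disk}
  Let \(B\) be an admissible enlargement
  and \(\phi\) a monic polynomial of degree~\(n\)
  with \(\phi\notin S\cdot B^{\times}\).
  Put \(T=\{s\in S\mid s\phi\in B\}\).
  Then \(\phi\) is irreducible,
  \(B\) is contained in \(O=K[X]_{(\phi)}\),
  and every nonzero element of \(B\cap\phi O\)
  lies in \(s\phi B\) for some \(s\in T\).
\end{lemma}

\begin{proof}
  A reducible polynomial of degree~\(n\) lies in~\(S\),
  so \(\phi\) is irreducible and \(S\subset O^{\times}\).
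  Let \(I\) be the ideal of \(B_{0}=B\cap O\) generated by~\(T\phi\).
  By assumption \(I\subset\idl{m}_{B}\cap\phi O\),
  so \(1+I\) is a subgroup of~\(B_{0}^{\times}\).
  Let \(E\) be the additive group
  of polynomials of degree~\(<n\) that lie in~\(B\).
  Note that \(E\subset S^{+}\cup\{0\}\).

  Consider nonzero polynomials \(f\) and~\(g\) of degree~\(<n\).
  Write \(fg=h+q\phi\) with \(h\) and~\(q\) of degree~\(<n\);
  then \(h\neq0\).
  If \(fg/h\) were not in~\(B\),
  then \(q\phi/(fg)=1-h/(fg)\) would be a unit of~\(B\) by~\eqref{e:dich},
  contrary to the assumption on~\(\phi\).
  Hence \(q\phi/h=fg/h-1\) lies in~\(B\), and therefore in~\(I\).
  So \(fg\in h(1+I)\).
  Choosing \(g\) inverse to~\(f\) modulo~\(\phi\),
  we also get \(f^{-1}\in g(1+I)\).
  It follows that each element of~\(S\)
  lies in \(h(1+I)\) for some polynomial~\(h\) of degree~\(<n\).
  Thus \(S^{+}\subset E+I\),
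  and consequently \(E+I\) is a subring of~\(B_{0}\).

  Next, suppose that \(sf\in B\)
  with \(s\in S\) and \(f=\phi-c\), where \(\deg c<n\).
  If \(c=0\), then \(sf\in I\).
  Otherwise we have \(sc\in S^{+}\),
  for if not,
  \(\phi/c=1+(sf)/(sc)\) would be a unit of~\(B\) by~\eqref{e:dich}.
  Hence \(s\phi=sf+sc\in B\),
  and \(sf=s\phi-sc\in E+I\).

  By admissibility,
  each element of~\(B\) is therefore a fraction \((e+i)/(e'+i')\)
  with \(e\), \(e'\in E\), \(i\), \(i'\in I\), and \(e'+i'\in B^{\times}\).
  The last condition forces \(e'\neq0\),
  so the denominator is a unit of~\(O\).
  This proves \(B=B_{0}\).
  If the fraction lies in~\(\phi O\), then \(e=0\).
  Hence \(B\cap\phi O=I\).
  The ideals \(s\phi B\) for \(s\in T\)
  are totally ordered by~\eqref{e:dich},
  which gives the last assertion.
\end{proof}

\begin{lemma}\label{l:mono}
  In the situation of Lemma~\ref{l:disk},
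  \(\lambda\) extends to \(S'=S\times\phi^{\ZZ}\)
  in such a way that \(\psi\) extends to a ring map \(B[S'^{+}]\to R\)
  agreeing with \(\theta\lambda\) on \(S'^{+}=\lambda^{-1}(P)\).
\end{lemma}

\begin{proof}
  We look for \(\gamma\in G\) such that
  \begin{equation}\label{e:gamma}
    \lambda(s)\gamma\in P
    \quad\text{and}\quad
    \theta(\lambda(s)\gamma)=\psi(s\phi)
  \end{equation}
  for all \(s\in T\).
  For a single~\(s\), this is solvable because \(\theta\) is surjective.
  A solution for~\(s\) is a solution for every element of \(sS^{+}\).
  Hence any finitely many of these countably many conditions
  have a common solution.
  By saturation, all of them do.
  We put \(\lambda(\phi)=\gamma\).

  It remains to show that \(\sum_{i}b_{i}m_{i}=0\),
  with \(b_{i}\in B\) and \(m_{i}\in S'^{+}\),
  implies \(\sum_{i}\psi(b_{i})\theta\lambda(m_{i})=0\).
  The set \(S^{+}\cup T\phi\) lies in both \(B\) and~\(S'^{+}\),
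  and \(\psi=\theta\lambda\) on it by~\eqref{e:gamma}.
  So we may move a factor from this set between \(b_{i}\) and~\(m_{i}\)
  without changing either sum.
  If two of the~\(m_{i}\) have the same exponent of~\(\phi\),
  one is an \(S^{+}\)-multiple of the other,
  and we merge the two terms.
  We discard terms with \(b_{i}=0\).
  If at least two terms remain,
  consider the one with the smallest exponent.
  Since \(B\subset O\), its coefficient lies in \(B\cap\phi O\).
  By Lemma~\ref{l:disk},
  we can move a factor~\(s\phi\) from this coefficient to its monomial.
  This reduces the difference between the largest and the smallest exponent.
  Repeating, we reach a sum with at most one term.
  That term has coefficient zero, as \(B\) is a domain.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:var}]
  We carry out the inductive step.
  By Zorn's lemma, there is a maximal admissible enlargement~\(B\).
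  We claim that there are a group~\(S'\),
  equal to~\(S\) or of the form \(S\times\phi^{\ZZ}\) as above,
  an extension of~\(\lambda\) to~\(S'\),
  and an enlargement \(B'\supset S'^{+}\)
  with \(\psi=\theta\lambda\) on~\(S'^{+}\),
  such that
  every monic polynomial of degree~\(n\) lies in \(S'\cdot B'^{\times}\).

  If \(S'=S\) and \(B'=B\) do not work,
  there is a polynomial~\(\phi\) as in Lemma~\ref{l:disk}.
  We apply Lemma~\ref{l:mono}
  and let \(B'\) be the localization of \(B[S'^{+}]\).
  Suppose that \(u=\phi/c\) satisfies \(\lambda(u)\in P^{\times}\)
  for some \(c\in S\).
  Then \(S'^{+}=S^{+}\times u^{\ZZ}\),
  so \(B'\) is the localization of \(B[u]\) and hence admissible.
  It is larger than~\(B\), since \(u\) is a unit of~\(B'\) but not of~\(B\).
  This contradicts maximality.
  So for each nonzero polynomial~\(c\) of degree~\(<n\),
  one of \(\phi/c\) and \(c/\phi\) lies in~\(\idl{m}_{B'}\).
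  In both cases \(\phi-c\in S'\cdot B'^{\times}\),
  which proves the claim.

  Write each monic irreducible polynomial \(f\notin S'\) of degree~\(n\)
  as \(s_{f}u_{f}\) with \(s_{f}\in S'\) and \(u_{f}\in B'^{\times}\).
  By unique factorization,
  \(S_{n+1}\) is the product of~\(S'\)
  and the free abelian group~\(U\) on the~\(u_{f}\).
  Let \(\lambda(u_{f})\in P^{\times}\) be any preimage of \(\psi(u_{f})\).
  Then \(S_{n+1}^{+}=S'^{+}\times U\) lies in~\(B'\),
  and \(\psi=\theta\lambda\) on it.
  Restricting \(\psi\) from~\(B'\) to~\(A_{n+1}\) completes the step.

  In the limit,
  \(\lambda\) is defined on \(K(X)^{\times}\)
  and \(\psi\) on \(A=\bigcup_{n}A_{n}\).
  By~\eqref{e:dich}, we have \(A=\lambda^{-1}(P)\cup\{0\}\).
  So we have obtained the desired lift.
\end{proof}

\subsection{The embedding}\label{ss:emb}

\begin{proof}[Proof of Theorem~\ref{t:emb}]
  Choose a frame for~\(R\) as in Lemma~\ref{l:frame}
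  and pass to its ultrapower.
  We first define a lift on \(K_{0}=\Frac k\).
  If \(R\) contains~\(K_{0}\),
  we let \(\lambda\) be the composite
  \(K_{0}^{\times}\to R^{\times}\to P^{\times}\).
  Otherwise \(K_{0}=\QQ\) and \(R\) has residue characteristic \(p>0\).
  Then we define \(\lambda\) on \(\ZZ_{(p)}^{\times}\) in the same way
  and let \(\lambda(p)\) be any preimage of \(p\in R\);
  the resulting valuation ring is~\(\ZZ_{(p)}\).
  Now enumerate~\(R\),
  apply Proposition~\ref{p:var} to each element in turn,
  and take the union.
\end{proof}

We use Theorem~\ref{t:emb} through the following consequence:

\begin{corollary}\label{c:inj}
  Let \(R\) be a countable chain ring with base~\(k\).
  Then there are a valuation domain \(V\supset k\)
  and an injective ring map \(R\to V/J\), for some ideal~\(J\),
  with the following property:
  For any functor~\(F\) from \(R\)-algebras to abelian groups
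  that preserves filtered colimits,
  \(F(R)\to F(V/J)\) is injective.
\end{corollary}

\begin{proof}
  Let \(V/J\) be the image of the map in Theorem~\ref{t:emb}.
  Write it as a filtered colimit
  of finitely presented \(R\)-algebras~\(A_{i}\).
  Each~\(A_{i}\) maps to~\(R^{*}\),
  so by \L o\'s's theorem it has an \(R\)-algebra map to~\(R\).
  Hence each \(F(R)\to F(A_{i})\) is injective.
\end{proof}

\section{Cotangent complexes}\label{s:cot}

We now prove Theorem~\ref{main_cot}.
Section~\ref{ss:gr} recalls the case of valuation domains.
We bound the flat dimension in Section~\ref{ss:fd}
and the projective dimension in Section~\ref{ss:pd}.

Throughout,
\(R\) is a chain ring with base~\(k\) and residue field~\(\kappa\),
and \(a\) is a nonzero nonunit.
We write \(S=R/a\) and \(L=L_{S/k}\).

\subsection{A review of valuation domains}\label{ss:gr}

The following is~\cite[Theorem~6.5.8\,(ii) and Corollary~6.5.21]{GR}:

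\begin{theorem}[Gabber--Ramero]\label{t:gr}
  Let \(V_{0}\subset V\) be the valuation rings
  of an extension of valued fields,
  with \(\Frac V_{0}\) perfect.
  Then \(L_{V/V_{0}}\simeq\Omega_{V/V_{0}}\).
  If \(V_{0}\) is a perfect field, this module is flat.
\end{theorem}

Every module over a valuation domain has flat dimension \(\leq1\).
So for a valuation domain \(V\supset k\),
the complex \(L_{V/k}\) has flat dimension~\(\leq1\),
and \(L_{V/k}\otimes_{k}\Frac k\) is a flat module.

\subsection{Flat dimension}\label{ss:fd}

Suppose that \(x^{2}\mid a\),
and write \(a=xy\) with \(x\mid y\).
We have a map \(A=k[X,Y]/(XY)\to S\),
and \(L_{A/k}\) is the two-term complex \(A\to A^{2}\)
given by \((Y,X)\).
Its differential vanishes over~\(R/x\),
so the term in degree one gives a map
\begin{equation*}
  e\colon(R/x)[1]\to L\otimes_{S}R/x.
\end{equation*}
We write \(C_{x}\) for the cone of~\(e\).

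\begin{proposition}\label{p:fd}
  The complex~\(L\) has flat dimension~\(\leq1\) over~\(S\).
  The complex~\(C_{x}\) has flat dimension~\(\leq1\) over~\(R/x\),
  and \(C_{x}\otimes_{k}\Frac k\) is a flat \(R/x\)-module.
\end{proposition}

\begin{proof}
  First assume that \(R=V/J\) for a valuation domain \(V\supset k\).
  As \(a\neq0\), we have \(S=V/\pi\) for any preimage~\(\pi\) of~\(a\).
  The cofiber sequence
  \begin{equation*}
    L_{V/k}\otimes_{V}S\to L\to L_{S/V}\simeq S[1]
  \end{equation*}
  gives the first assertion.
  For the others,
  take \(\pi\) to be the product of preimages of \(x\) and~\(y\).
  By functoriality along the resulting map \(k[X,Y]\to V\),
  the composite of~\(e\) with \(L\otimes_{S}R/x\to(R/x)[1]\)
  is the identity.
  Hence \(C_{x}\simeq L_{V/k}\otimes_{V}R/x\),
  and Theorem~\ref{t:gr} applies.

  Next assume that \(R\) is countable.
  For an \(S\)-module~\(M\),
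  the functor on \(R\)-algebras
  \begin{equation*}
    B\mapsto
    H_{i}\bigl(L_{(B/a)/k}\otimes_{B/a}(B\otimes_{R}M)\bigr),
  \end{equation*}
  where \(B\otimes_{R}M\) is the underived tensor product,
  preserves filtered colimits.
  So does its analog for the cone of~\(e\) and an \(R/x\)-module~\(M\).
  Each assertion is the vanishing of such functors at \(B=R\):
  for \(i\geq2\),
  or, in the last case, for \(i\geq1\)
  and \(M\) a vector space over \(\Frac k\).
  Thus Corollary~\ref{c:inj} reduces us to the first case.

  In general,
  \(R\) is the filtered union of its countable chain subrings
  containing the chosen elements.
  The homology groups in question are the colimits
  of those for these subrings,
  with the same coefficient module~\(M\).
\end{proof}

\subsection{Projective dimension}\label{ss:pd}

In this subsection, \(R\) is short.
We call an \(S\)-module~\(M\) \emph{good}
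if \(\Ext^{i}_{S}(L,M)=0\) for all \(i\geq2\).
Extensions of good modules are good,
and we have to show that all modules are.

\begin{lemma}\label{l:red}
  Assume that all \(R/x\)-modules are good whenever \(x^{2}\mid a\).
  If \(k=\ZZ\), assume also that no prime number is nilpotent in~\(S\).
  Then all \(S\)-modules are good.
\end{lemma}

\begin{proof}
  Let \(\idl{q}\) be the radical of~\((a)\).
  Suppose first that \(a=xy\) with \(x\), \(y\in\idl{q}\).
  We may assume \(x\mid y\).
  Since \(x\) is nilpotent in~\(S\),
  each \(S\)-module is a finite extension of \(R/x\)-modules,
  and we are done.

  Otherwise, each \(z\in\idl{q}\) either is a multiple of~\(a\)
  or satisfies \(zb=a\) for some \(b\notin\idl{q}\).
  So \(S_{\idl{q}}\) is a field,
  and by assumption it contains the perfect field \(\Frac k\).
  Hence \(L_{\idl{q}}\) is a flat \(S\)-module in degree zero,
  and it has projective dimension~\(\leq1\) by Proposition~\ref{p:flat}.
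  By shortness,
  \(S_{\idl{q}}\) is obtained by inverting
  countably many elements \(b_{n}\notin\idl{q}\).
  They satisfy \(b_{n}^{2}\mid a\),
  so Lemma~\ref{l:glue} applies.
\end{proof}

\begin{lemma}\label{l:equal}
  If \(R\) contains a field,
  then both \(L\) and \(L_{S/\ZZ}\) have projective dimension~\(\leq1\).
\end{lemma}

\begin{proof}
  Suppose that \(x^{2}\mid a\).
  By Proposition~\ref{p:fd}, \(C_{x}\) is a flat module.
  By Proposition~\ref{p:flat},
  \(L\otimes_{S}R/x\) then has projective dimension~\(\leq1\) over~\(R/x\).
  So Lemma~\ref{l:red} gives the assertion for~\(L\).
  When \(k=\FF_{p}\), the one for \(L_{S/\ZZ}\) follows
  from the cofiber sequence \(S[1]\to L_{S/\ZZ}\to L\).
\end{proof}

If \(R\) contains no field,
then \(k=\ZZ\), the field~\(\kappa\) has characteristic \(p>0\),
and \(p\neq0\) in~\(R\).

\begin{lemma}\label{l:modp}
  If \(R\) contains no field,
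  then every \(S\)-module killed by~\(p\) is good.
\end{lemma}

\begin{proof}
  If \(p\nmid a\),
  then \(S\) is the quotient of~\(R/p\) by the nonzero element~\(a\),
  and we apply Lemma~\ref{l:equal} to~\(R/p\).
  If \(p\) generates the maximal ideal,
  then a module~\(M\) killed by~\(p\) is a \(\kappa\)-vector space,
  and \(\Ext^{i}(L,M)=\Hom_{\kappa}(H_{i}(L\otimes\kappa),M)\)
  vanishes for \(i\geq2\) by Proposition~\ref{p:fd}.

  In the remaining case,
  \(p\mid a\) and \(p=c'c\) for nonunits \(c'\mid c\).
  Since \(p\mid c^{2}\),
  it suffices to treat modules over \(S'=R/c\).
  The element~\(c\) is nonzero in~\(R/p\),
  so \(L_{S'/\ZZ}\) has projective dimension~\(\leq1\)
  by Lemma~\ref{l:equal}.
  In view of the cofiber sequence
  \begin{equation*}
    L\otimes_{S}S'\to L_{S'/\ZZ}\to L_{S'/S},
  \end{equation*}
  it is enough to represent \(L_{S'/S}\)
  by a complex of free modules in degrees \(0\), \(1\), and~\(2\).

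  Write \(a=cd\).
  By~\eqref{e:ann},
  we have \(\Ann_{S}(c)=(d)\) and \(\Ann_{S}(d)=(c)\).
  Consider \(A=\ZZ[X,Y]/(XY)\to S\)
  given by \(X\mapsto c\) and \(Y\mapsto d\).
  The periodic resolution of~\(A/X\) over~\(A\)
  remains a resolution after tensoring with~\(S\).
  Hence \(L_{S'/S}\) is the base change of \(L_{(A/X)/A}\).
  The latter is the cone of
  \(L_{A/\ZZ}\otimes_{A}A/X\to\Omega_{\ZZ[Y]/\ZZ}\),
  so it has the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_cot}]
  By Proposition~\ref{p:fd} and Lemma~\ref{l:equal},
  it remains to treat a short~\(R\) that contains no field.
  If \(p\) is nilpotent in~\(S\), Lemma~\ref{l:modp} suffices.
  Otherwise, by Lemma~\ref{l:red},
  we need only show that for each nonunit~\(x\) with \(x^{2}\mid a\),
  the complex~\(C_{x}\) has projective dimension~\(\leq1\) over~\(R/x\).

  We apply Lemma~\ref{l:glue} with \(b_{n}=p\).
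  Its second condition holds by
  Propositions~\ref{p:fd} and~\ref{p:flat},
  since \(C_{x}[p^{-1}]=C_{x}\otimes\QQ\).
  For the first, put \(B=R/(x,p)\) and consider
  \begin{equation*}
    \Ext^{1}_{S}(L,B)\to\Ext^{1}_{S}(L,\kappa)\xrightarrow{e^{*}}\kappa.
  \end{equation*}
  The first map is surjective by Lemma~\ref{l:modp}.
  The second is surjective because
  \(\Ext^{2}_{R/x}(C_{x},\kappa)=0\) by Proposition~\ref{p:fd}.
  So some map \(L\otimes_{S}B\to B[1]\)
  composes with \(e\otimes B\) to a unit.
  Therefore \(C_{x}\otimes_{R/x}B\)
  is a direct summand of \(L\otimes_{S}B\),
  and the first condition follows from Lemma~\ref{l:modp}.
\end{proof}

\section{Deformations}\label{s:def}

We prove Theorems~\ref{main_short} and~\ref{main_max}
in Section~\ref{ss:ex}
and Theorem~\ref{main_uni} in Section~\ref{ss:uni}.
We use the following facts from~\cite[Chapter~III]{Illusie}:
\begin{itemize}
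  \item
    Square-zero extensions of a \(k\)-algebra~\(S\) by a module~\(M\)
    are classified by \(\Ext^{1}(L_{S/k},M)\).
  \item
    Let \(A'\to A\) be a square-zero extension with ideal~\(I\),
    let \(B\) be an \(A\)-algebra,
    and let \(I\to M\) be an \(A\)-linear map to a \(B\)-module.
    If \(\Ext^{2}(L_{B/A},M)=0\),
    there is a square-zero extension of \(A'\)-algebras of~\(B\) by~\(M\)
    that induces the given map on~\(I\).
  \item
    The obstruction to lifting a map of \(k\)-algebras with source~\(V\)
    along a square-zero extension with ideal~\(M\)
    lies in \(\Ext^{1}(L_{V/k},M)\).
    It is functorial in the extension.
\end{itemize}

\subsection{Existence}\label{ss:ex}

\begin{proposition}\label{p:def}
  Let \(R\) be a chain ring with base~\(k\)
  and \(a\) a nonzero element with \(a^{2}=0\).
  Put \(S=R/a\),
  and assume that \(\Ext^{2}_{S}(L_{S/k},\idl{b})=0\)
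  for every ideal \(\idl{b}\subset S\).
  Then there are a valuation domain~\(V\) over~\(k\),
  a surjection \(V\to R\),
  and a preimage~\(t\) of~\(a\)
  such that \(V\) is \(t\)-adically complete and \(V/t=S\).
\end{proposition}

\begin{proof}
  The ring~\(R\) is a square-zero extension of~\(S\)
  by the cyclic module \(aR\simeq S/\idl{b}\).
  By assumption, its class comes from \(\Ext^{1}(L_{S/k},S)\).
  So there is a square-zero extension~\(R_{2}\) of~\(S\)
  by a free module~\(St\),
  together with a surjection \(R_{2}\to R\) sending \(t\) to~\(a\).

  Put \(A_{n}=k[t]/t^{n}\).
  Suppose that for some \(n\geq2\)
  we have an \(A_{n}\)-algebra~\(R_{n}\) with
  \begin{equation*}
    R_{n}/t=S,\qquad
    \Ann(t^{n-1})=(t),\qquad
    \Ann(t)=(t^{n-1}).
  \end{equation*}
  These conditions say that
  \(R_{n}\) and~\(k\) are Tor-independent over~\(A_{n}\),
  with tensor product~\(S\).
  Hence
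  \(\Ext^{2}_{R_{n}}(L_{R_{n}/A_{n}},S)=\Ext^{2}_{S}(L_{S/k},S)=0\).
  So there is an \(A_{n+1}\)-algebra~\(R_{n+1}\)
  such that \(R_{n+1}/t^{n}=R_{n}\) and \(\Ann(t^{n})=(t)\).
  An element of~\(R_{n+1}\) killed by~\(t\) has the form \(t^{n-1}z\),
  as we see in~\(R_{n}\),
  and then \(t^{n}z=0\) gives \(z\in(t)\).
  Thus \(\Ann(t)=(t^{n})\), and the construction continues.

  Let \(V=\varprojlim_{n}R_{n}\).
  It is a \(t\)-adically complete local ring
  with \(V/t=S\) that surjects onto~\(R\),
  and \(t\) is not a zero divisor in it.

  We claim that each \(x\in V\setminus(t)\) divides~\(t\).
  Its image in~\(R\) is not in~\((a)\), so it divides~\(a\).
  As the kernel of \(V\to R\) is contained in~\((t)\),
  we get \(t=xy+tw\) with \(tw\) mapping to zero in~\(R\).
  Since \(a\neq0\), the element~\(w\) is not a unit,
  and the claim follows.

  Each nonzero element of~\(V\) has the form \(t^{n}x\) with \(x\notin(t)\).
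  By the claim, it divides \(t^{n+1}\).
  So \(V\) is a domain,
  and \(t^{n}x\) divides \(t^{n'}x'\) whenever \(n<n'\).
  Finally, for \(x\), \(x'\notin(t)\),
  one of them divides the other modulo~\(t\),
  and hence in~\(V\) by the claim.
  Therefore \(V\) is a valuation domain.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main_short} and~\ref{main_max}]
  We may assume that \(R\) is not a domain.
  Then \(xa=0\) for some nonzero elements \(x\mid a\), and so \(a^{2}=0\).
  If \(R\) is short,
  Proposition~\ref{p:def} applies by Theorem~\ref{main_cot}.

  Suppose that \(R\) is maximal.
  Each ideal~\(\idl{b}\) of \(S=R/a\) is linearly compact,
  and hence pure-injective~\cite{Warfield}.
  So \(\idl{b}\) is a direct summand of
  \(M^{\vee}=\Hom_{\ZZ}(M,\QQ/\ZZ)\) for \(M=\idl{b}^{\vee}\).
  By Theorem~\ref{main_cot},
  \begin{equation*}
    \Ext^{2}_{S}(L_{S/k},M^{\vee})=H_{2}(L_{S/k}\otimes_{S}M)^{\vee}=0,
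  \end{equation*}
  so Proposition~\ref{p:def} applies again.
  It remains to see that the resulting~\(V\) is maximal.
  Each \(V/t^{n}\) is linearly compact,
  being a finite extension of copies of~\(S\).
  Given a chain of cosets in~\(V\),
  either all of its ideals contain a fixed~\(t^{n}\),
  or they become arbitrarily small \(t\)-adically.
  In the first case, we use the linear compactness of \(V/t^{n}\).
  In the second, we use the completeness of~\(V\)
  and the fact that all of its ideals are closed.
\end{proof}

\subsection{Uniqueness}\label{ss:uni}

Here the obstruction group need not vanish.
We show that it is killed by the maximal ideal.
As usual in almost ring theory~\cite{GR},
this lets us lift at the cost of an arbitrarily small loss of precision.

\begin{lemma}\label{l:almost}
  Let \(V\) be as in Theorem~\ref{main_uni} and not discrete.
  Let \(M\) be a \(V\)-module killed by a nonzero element.
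  Then \(\Ext^{1}_{V}(L_{V/\FF_{p}},M)\)
  is killed by each nonunit \(\varpi\in V\).
\end{lemma}

\begin{proof}
  We may assume \(\varpi\neq0\).
  By Theorem~\ref{t:gr},
  \(L_{V/\FF_{p}}\) is a torsion-free module,
  and its rank is finite because \([K:K^{p}]\) is.
  Its maximal divisible submodule is a \(K\)-vector space,
  so it has no nonzero \(\Ext\) groups to~\(M\).
  We may thus replace \(L_{V/\FF_{p}}\)
  with the quotient~\(N\) by this submodule.
  As \(N\) contains no line,
  its gauge is a norm on the finite-dimensional space \(N\otimes_{V}K\).
  Since \(K\) is complete,
  this space has an \(\alpha\)-cartesian basis
  for every \(\alpha>1\); see~\cite[Section~2.6]{BGR}.
  The value group is dense,
  so after rescaling such a basis for \(\alpha\) close to~\(1\),
  we obtain a free module~\(N'\) with \(\varpi N\subset N'\subset N\).
  Hence multiplication by~\(\varpi\) on~\(N\)
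  factors through a free module.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_uni}]
  Each of \(V\) and~\(V'\) is discrete
  if and only if the maximal ideal of the common quotient is principal.
  In that case, both are power series rings
  over the common residue field by~\cite{Cohen}.
  So we assume that neither is discrete.
  We can choose a nonzero nonunit \(\eta\in V'\)
  for which there is a surjection \(\phi_{3}\colon V\to V'/\eta^{3}\).
  Let \(\varpi\) be a preimage of~\(\eta\).

  For \(n\geq3\),
  suppose that \(\phi_{n}\colon V\to V'/\eta^{n}\)
  agrees with~\(\phi_{3}\) modulo~\(\eta^{2}\).
  Consider the map from the square-zero extension
  \(V'/\eta^{2n}\to V'/\eta^{n}\)
  to the square-zero extension
  \(V'/\eta^{n+1}\to V'/\eta^{n-1}\).
  The induced map on ideals
  \begin{equation*}
    (\eta^{n})/(\eta^{2n})\to(\eta^{n-1})/(\eta^{n+1})
  \end{equation*}
  is \(\eta\) times the linear map given by \(\eta^{n}\mapsto\eta^{n-1}\).
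  Since \(\phi_{n}(\varpi)\) is \(\eta\) times a unit,
  Lemma~\ref{l:almost} shows that
  it induces zero on \(\Ext^{1}_{V}(L_{V/\FF_{p}},-)\).
  Hence the reduction of~\(\phi_{n}\) modulo \(\eta^{n-1}\)
  lifts to a map \(\phi_{n+1}\colon V\to V'/\eta^{n+1}\).

  The maps~\(\phi_{n}\) converge to a ring map \(\phi\colon V\to V'\)
  that agrees with~\(\phi_{3}\) modulo~\(\eta^{2}\).
  It sends~\(\varpi\) to a generator of~\((\eta)\)
  and is surjective modulo~\(\eta\),
  so it is surjective by completeness.
  Its kernel is a prime ideal not containing~\(\varpi\),
  which is zero because \(V\) has rank one.
\end{proof}

\end{document}
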